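\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathbb{E}}

\title{On the Tightness of Partition Arguments\\
for Deterministic Multiparty Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard way to prove that $k$ players must communicate a lot is to
split them into two groups and apply a two-party lower bound. Draisma,
Kushilevitz and Weinreb (2009) showed that such \emph{partition arguments}
can be exponentially weak for randomized and nondeterministic protocols.
They left the deterministic case open, even for three players, and tied it
to a generalization of the log-rank conjecture.

We settle this question unconditionally. For every fixed $k$, the
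deterministic number-in-hand complexity of a total function is bounded by a
polynomial in the two-party complexities of its partitions. It follows that
the $k$-party log-rank conjecture is equivalent to the two-party one. The
proof builds on an idea that Feldman, Muthukrishnan, Sidiropoulos, Stein and
Svitkina used for one-way protocols: an input that cannot be seen is
replaced by a guessed input consistent with the messages. We also show that
the result fails for promise problems, and that the number of partitions it
uses cannot be reduced.
\end{abstract}

\section{Introduction}

Many computations take an input that is divided among several machines.
We have good tools for bounding the communication between two machines, and
far fewer for three or more. The usual remedy is to merge the machines into
two groups and count only the bits that pass between the groups. This makes
all communication inside a group free, so it might overlook the real
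difficulty of a problem.

Draisma, Kushilevitz and Weinreb~\cite{DKW} asked how much can be
overlooked. In this paper we answer their question for deterministic
protocols: for any fixed number of players, the loss is at most polynomial.

\subsection{Protocols and partitions}

Let $f:X_1\times\dots\times X_k\to\{0,1\}$, where the sets $X_j$ are finite
and nonempty. Player $j$ knows $x_j\in X_j$. The players write bits on a
shared board, whose contents determine who writes next and, at the end, the
output. We write $D(f)$ for the least worst-case number of bits written by a
deterministic protocol for $f$. A \emph{box} is a set
$B=B_1\times\dots\times B_k$ with \emph{sides} $B_j\subseteq X_j$. The inputs
that lead to a given leaf of a protocol form a box. This box is
\emph{monochromatic}: $f$ takes a single value on it, its \emph{color}.

For $S\subseteq[k]$, let $D_S(f)$ be the deterministic two-party complexity
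of $f$ when one party holds the inputs in $S$ and the other holds the rest.
We abbreviate $D_{\{j\}}$ to $D_j$. A partition argument is an application
of the inequality $D(f)\ge D_S(f)$.

\medskip\noindent{\bf Example.}
Let $X_1,X_2,X_3$ be families of sets, and let $f$ indicate whether
$x_1\cap x_2\cap x_3$ is nonempty. A party holding both $x_2$ and $x_3$ can
base its messages on $x_2\cap x_3$. Two separate players may be unable to
decide cheaply whether this set is empty, even when $f$ itself is easy (for
instance, when $X_1$ contains only singletons). So we cannot expect to
simulate a two-party protocol message by message.

\subsection{How tight are partition arguments?}

For one-way protocols the answer comes from an argument of Feldman,
Muthukrishnan, Sidiropoulos, Stein and Svitkina~\cite{FMSSS}, who used it to
turn streaming algorithms for symmetric functions into distributed ones.
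Suppose that each player has a $c$-bit message from which the other players,
merged together, can compute $f$. Let all $k$ players write these messages.
Now guess, for each $j$, any input $x_j'$ that would have produced the same
message as $x_j$. Replacing $x_j$ by $x'_j$ does not change the value of $f$,
whatever the other inputs are. Making the replacements one at a time gives
$f(x'_1,\dots,x'_k)=f(x_1,\dots,x_k)$, so $kc$ bits suffice. Bar-Yossef,
Jayram, Kumar and Sivakumar~\cite{BJKS} had earlier related one-way and
simultaneous protocols under product distributions.

Removing interaction can cost an exponential, so for general protocols this
argument gives only $D(f)\le k2^c$, where $c=\max_jD_j(f)$. We know of no
earlier general bound that is subexponential in $c$. Draisma et
al.~\cite{DKW} showed that an exponential gap does occur in the randomized
and nondeterministic models: there is a three-player function of complexity
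$\Omega(n)$ for which partition arguments give only $O(\log n)$. For
deterministic protocols they showed that a large gap would refute a
generalized log-rank conjecture. This conjecture says that, for fixed $k$,
$D(f)$ is polylogarithmic in the rank of $f$ as a real tensor.

Other multiparty results do not decide the question. Dolev and
Feder~\cite{DF} bound $D(f)$ in terms of covers by $k$-dimensional boxes,
which two-party protocols do not supply. Symmetrization~\cite{PVZ} improves
on partition arguments by factors that grow with $k$, whereas the question
here is open already for $k=3$.

\subsection{Our Results}

\begin{itemize}
\item For every fixed $k$ and every total function $f$, we show that
$D(f)$ is at most polynomial in $\max_S D_S(f)$. In fact it is enough to
consider $k-1$ partitions, each of which separates one player from the rest.
As a consequence, the generalized log-rank conjecture for any fixed $k\ge3$
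is equivalent to the log-rank conjecture for matrices.

\item We show by simple examples that the statement is false for promise
problems, and false if only $k-2$ of these partitions are considered.
\end{itemize}

Our exponent is $25$ for three players, and we have not tried to optimize
it. It grows exponentially with $k$, so the theorem is useful only when the
number of players is small.

\subsection{Techniques}

Take a two-party protocol between player 1 and the rest, and one of its
leaves $A\times W'$. The other players cannot tell whether their joint input
$w$ lies in $W'$. As in~\cite{FMSSS}, we let them \emph{guess} inputs
$x\in A$, that is, inputs of player 1 consistent with the transcript, and
evaluate $f(x,w)$ on the guesses. This is a problem with one player fewer,
so by induction it is easy.

In the one-way case a single guess is as good as the true input. Here,
random guesses only certify that $f(\cdot,w)$ has the right value on most of
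$A$, as in dependent random choice~\cite{FS}. An error rate of
$1/\mathrm{poly}(c)$ remains, and we need an exponentially small one. We
obtain it by showing that guesses are good enough to \emph{eliminate}
leaves. We first reweight the inputs so that the tests for different leaves
become nearly independent. The reweighting minimizes an entropy, and is
related to correlation rounding~\cite{RT}. If most leaves still passed their
tests with noticeable probability, we could use the two-party protocol to
solve set disjointness too cheaply. Hence half of the leaves of one color
can be discarded. Such halving goes back to Aho, Ullman and
Yannakakis~\cite{AUY}. Repeating it makes one color exponentially rare, and
an argument of Gavinsky and Lovett~\cite{GL} then yields a large
monochromatic box.

For two players, large monochromatic rectangles give a protocol, because one
player can halve the rank by announcing membership in the
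rectangle~\cite{LS,NW}. For three players the same calculation may require
two players to announce membership together, and the recursion breaks down.
We repair it by replacing rank with a dual form of Strassen's support
functional~\cite{Str}. We show that a \emph{single} player can always reduce
this quantity.

\section{Main Result}

In this section we show how to build a $k$-party protocol from two-party
protocols.

\subsection{Preliminaries}

Let $T$ be a real function on $X_1\times\dots\times X_k$. Its $j$th
\emph{flattening} is the matrix of its values, with rows indexed by $X_j$ and
columns by the remaining inputs. If $V_j\subseteq\mathbb R^{X_j}$ is the
column space of this matrix, then $T\in V_1\otimes\dots\otimes V_k$. In
particular, the rank of each flattening is at most the product of the ranks
of the others. If $D_j(f)\le c$, then the $j$th flattenings of $f$ and of
$1-f$ have rank at most $2^c$. For $x\in X_1$, the \emph{slice} $f_x$ is the
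$(k-1)$-player function $f(x,\cdot)$.

\begin{definition}
Let $s$ be an integer with $s\ge k\ge3$. A function $f$ is
\emph{$s$-simple} if $D_1(f)\le s$, every slice has $D(f_x)\le s$, and all
flattenings of $f$ and $1-f$ have rank at most $2^s$.
\end{definition}

The restriction of an $s$-simple function to a nonempty box is again
$s$-simple.

We write $\pi=\pi_1\times\dots\times\pi_k$ for a product distribution, $\mu$
for the uniform one, and $\KL$ for relative entropy with natural logarithms.
Thus $\KL(\pi\|\mu)=\sum_j\KL(\pi_j\|\mu_j)$. A set of inputs for some of the
players is identified with the set of full inputs that extend them.

We use the randomized lower bound for unique disjointness. The two
probabilities below can be changed to any other constants by repetition.

\begin{lemma}[\cite{KS,Raz}]\label{lem:disj}
There is an integer $C_0$ with the following property. Suppose that two
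parties hold $S,S'\subseteq[n]$, and that a public-coin protocol with at most
$s$ bits accepts with probability at most $2/3$ whenever
$S\cap S'=\emptyset$, and at least $5/6$ whenever $|S\cap S'|=1$. Then
$n\le C_0s$.
\end{lemma}

The next lemma is proved for matrices in~\cite{GL}.

\begin{lemma}\label{lem:round}
Let $T$ be $\{0,1\}$-valued, with all flattenings of rank at most $r$, where
$r\ge1$. If $\E_\pi T<(2r)^{-k}$ for a product distribution $\pi$, then $T$
vanishes on a box $B$ with $\pi_j(B_j)\ge1/2$ for every $j$.
\end{lemma}

\begin{proof}
We choose sets $C_j\subseteq B_j\subseteq X_j$ for $j=1,\dots,k$ in turn. Let
$e_0=\E_\pi T$. Given $C_1,\dots,C_{j-1}$, put
\[
u_j(x_j)=\sum_{x_1\in C_1,\dots,x_{j-1}\in C_{j-1}}
\E_{x_{j+1},\dots,x_k}\,T(x_1,\dots,x_k),
\qquad B_j=\{x_j:u_j(x_j)\le2e_{j-1}\}.
\]
Let $C_j\subseteq B_j$ index at most $r$ rows of the $j$th flattening that
span all rows in $B_j$, and let $e_j=\sum_{x_j\in C_j}u_j(x_j)$. The mean of
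$u_j$ is $e_{j-1}$, so $\pi_j(B_j)\ge1/2$ by Markov's inequality. Also
$e_j\le2re_{j-1}$, so $e_k<1$. But $e_k$ counts the ones of $T$ in
$C_1\times\dots\times C_k$. Hence $T$ vanishes there, and by linearity in
each coordinate it vanishes on $B$.
\end{proof}

\subsection{Statement of the result}

\begin{theorem}\label{thm:main}
There is an absolute constant $s_0$ such that the following holds for all
integers $k\ge2$ and $c\ge1$. If $f:X_1\times\dots\times X_k\to\{0,1\}$
satisfies $D_j(f)\le c$ for $j=1,\dots,k-1$, then
\[
D(f)\le(s_0c)^{25^{k-2}}.
\]
\end{theorem}

\noindent In particular, $D(f)$ and $\max_SD_S(f)$ are polynomially related
for every fixed $k$.

\subsection{Proof of Theorem~\ref{thm:main}}

The proof is by induction on $k$. The inductive step is to show that an
$s$-simple function has $D(f)\le s^{25}$, once $s$ exceeds an absolute
constant. It has three parts:

\medskip
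{\bf (i)} reweighting the inputs so that a given family of sets becomes
nearly independent,

\smallskip
{\bf (ii)} using guessed inputs to find a large monochromatic box, and

\smallskip
{\bf (iii)} turning large monochromatic boxes into a protocol.

\medskip\noindent
We treat them in this order and then combine them. Throughout, $s$ is
sufficiently large, $3\le k\le s$, and
\[
\begin{array}{lll}
n=C_0s+1, & \delta=1/(1000nk), & \theta=2^{-2s^2},\\[3pt]
m=100ns^2+1,\quad & L=ms, & \Lambda=2+L+\ln(1/\theta),\\[3pt]
\eta=2^{s+1}e^{-m/50}, & \gamma=\frac14(\delta\theta2^{-L})^n,\quad &
\lambda=\delta^3/(12\Lambda\ln(1/\gamma)).
\end{array}
\]
Here $m$ will be the number of guesses in a test, and $\theta$ the
probability below which a leaf is discarded. We have $\Lambda=O(s^4)$,
$\ln(1/\gamma)=O(s^5)$ and $1/\lambda=O(s^{15})$, with absolute constants.
Since $\eta\le2^{s+1}e^{-2ns^2}$ and $\theta^n=2^{-2ns^2}$, for large $s$ we
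also have
\begin{equation}\label{eq:par}
9s\Lambda\,\eta<\theta^n/4
\qquad\text{and}\qquad
9s\Lambda\,2^s\theta<2^{-s(s+1)} .
\end{equation}

\paragraph{Independence.}
Call two sets $E,E'\subseteq X_j$ \emph{nearly independent} under $\pi$ if
\[
|\pi_j(E\cap E')-\pi_j(E)\pi_j(E')|\le\delta\,\pi_j(E)\pi_j(E').
\]
If a set $P$ with $\pi(P)>0$ comes with a partition into boxes, a
\emph{random box of $P$} is a part $R$ chosen with probability
$\pi(R)/\pi(P)$.

The next lemma makes a typical box nearly independent of any fixed set that
is not too small. It does so at a small increase in a cost function $G$. The
cost keeps the distribution close to uniform, and keeps the probability of
unwanted inputs low.

\begin{lemma}\label{lem:indep}
Let $G(\pi)=\lambda\KL(\pi\|\mu)+\E_\pi g$, where $g\ge0$ is any function of
the input. Let $J\subseteq[k]$, and let $\omega$ be a distribution on
finitely many indices $i$. For each $i$, let $P_i$ be a set of inputs
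partitioned into at most $2^L$ boxes. Then for every product distribution
$\pi^0$ there is a product distribution $\pi$ such that:
\begin{enumerate}
\item the support of $\pi$ lies in that of $\pi^0$, and $\pi_j=\pi_j^0$ for
$j\notin J$;
\item $G(\pi)\le G(\pi^0)+\Lambda$;
\item for every $j\in J$ and every $E\subseteq X_j$ with
$\pi_j(E)\ge\gamma$,
\[
\sum_{i:\ \pi(P_i)\ge\theta}\omega(i)\,
\Pr_R\big[R_j\text{ and }E\text{ are not nearly independent}\big]\le\delta/4,
\]
where $R$ is a random box of $P_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi(u)=u\ln(e/u)$, with $\varphi(0)=0$, and define
\[
Z_i(\pi)=\sum_{R\text{ a part of }P_i}\varphi(\pi(R)),
\qquad
\Psi(\pi)=\sum_i\omega(i)\ln(\theta+Z_i(\pi)).
\]
If $\pi(P_i)=p$, then concavity of $\varphi$ gives
$0\le Z_i(\pi)\le p(1+L+\ln(1/p))\le1+L$. So $\Psi$ takes values in an
interval of length at most $\Lambda$, and
\begin{equation}\label{eq:Z}
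\theta+Z_i(\pi)\le\Lambda\,\pi(P_i)\qquad\text{whenever }\pi(P_i)\ge\theta.
\end{equation}
Let $\pi$ minimize the continuous function $\Psi+G$ over the compact set of
product distributions that satisfy item 1. Comparing $\pi$ with $\pi^0$
gives item 2.

For item 3, let $\pi'$ be $\pi$ conditioned on $x_j\in E$. For all small
$\tau$ of either sign, $(1-\tau)\pi+\tau\pi'$ is a product distribution that
satisfies item 1 and has the same support as $\pi$. Along this line $\Psi$
and $G$ are differentiable at $\tau=0$, and their derivatives satisfy
$\dot\Psi+\dot G=0$ by minimality. Direct calculation gives
\[
G(\pi')=G(\pi)+\dot G+\lambda\KL(\pi'\|\pi),
\qquad \KL(\pi'\|\pi)=\ln\frac1{\pi_j(E)}\le\ln\frac1\gamma .
\]
Boxes with $\pi(R)=0$ have probability zero along the whole line, and we
omit them. For the other boxes put
\[
\rho_R=\frac{\pi'(R)}{\pi(R)}=\frac{\pi_j(E\cap R_j)}{\pi_j(E)\pi_j(R_j)} .
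\]
With $h(\rho)=\rho\ln\rho-\rho+1\ge0$, we have the identity
$\varphi(\rho u)=\varphi(u)+\varphi'(u)(\rho u-u)-u\,h(\rho)$. Together with
concavity of the logarithm, it gives
\[
\Psi(\pi')\le\Psi(\pi)+\dot\Psi-\Delta,
\qquad\text{where}\quad
\Delta=\sum_i\omega(i)\,\frac{\sum_R\pi(R)h(\rho_R)}{\theta+Z_i(\pi)} .
\]
Since $(\Psi+G)(\pi')\ge(\Psi+G)(\pi)$, we conclude that
$\Delta\le\lambda\ln(1/\gamma)$. Finally, $h(\rho)\ge\delta^2/3$ whenever
$|\rho-1|>\delta$. By~\eqref{eq:Z}, the sum in item 3 is therefore at most
$3\Lambda\Delta/\delta^2\le\delta/4$.
\end{proof}

\paragraph{Finding a large monochromatic box.}
We now come to the main step, in which the players guess.

\begin{theorem}\label{thm:box}
Every $s$-simple function has a monochromatic box $B$ with
$\mu(B)\ge e^{-\sigma}$, where $\sigma=O(s^{20})$.
\end{theorem}

Write $W=X_2\times\dots\times X_k$. Fix a protocol of cost at most $s$
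between player 1 and the rest. Its leaves are at most $2^s$ sets
$A_i\times W_i$, with $A_i\subseteq X_1$ and $W_i\subseteq W$. Let $b_i$ be
the color of leaf $i$. The sets $W_i$ need not be boxes.

We maintain a product distribution $\pi$ and a set of \emph{discarded}
leaves, whose union we call $U$. The other leaves are \emph{live}. The cost
is
\[
G(\pi)=\lambda\KL(\pi\|\mu)+\frac{\pi(U)}{2^s\theta}.
\]
Initially $\pi=\mu$ and no leaf is discarded, so $G=0$. As long as both
colors have live leaves, we carry out the following \emph{phase}.

\begin{enumerate}
\item \emph{Reweight player 1.} Apply Lemma~\ref{lem:indep} with $J=\{1\}$ to
the sets $A_i$, each viewed as a single box. Here $\omega$ picks a uniform
color and then a uniform live leaf of that color. The distribution $\pi_1$
does not change again in this phase.

\item \emph{Guess.} Draw $m$ independent guesses $x$ from $\pi_1$, and for
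$w\in W$ let $M(w)$ be the majority of $f(x,w)$ over these guesses. For each
leaf with $\pi_1(A_i)\ge\theta$, draw $m$ further guesses from $\pi_1$
conditioned on $A_i$, and let
\[
P_i=\{w\in W:f(x,w)=b_i\text{ for all $m$ of these guesses }x\}.
\]
Note that $W_i\subseteq P_i$ for such leaves. For all other leaves let
$P_i=\emptyset$.

Call $w$ \emph{misleading} if $\Pr_{x\sim\pi_1}[f(x,w)=M(w)]<0.4$, or if
there is an $i$ with $w\in P_i$ and
$\Pr_{x\sim\pi_1}[f(x,w)=b_i\mid x\in A_i]<0.9$. By Hoeffding's inequality
and a union bound, a fixed $w$ is misleading with probability at most
$e^{-m/50}+2^s(0.9)^m\le\eta$. Fix guesses for which the set $F$ of
misleading inputs has $\pi(F)\le\eta$. For the rest of the phase use the cost
\[
G^+(\pi)=G(\pi)+\pi(F)/\eta .
\]

\item \emph{Choose a color.} Running the protocols for $m$ slices partitions
$W$ into at most $2^{ms}=2^L$ boxes, on each of which all $m$ slices are
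constant. So each $P_i$ is partitioned into at most $2^L$ boxes, and $W$ is
partitioned into at most $2^L$ boxes on which $M$ is constant.

Condition $\pi$ on a random box $V$ of this last partition. The result is a
product distribution. On average, $\pi(U)$ and $\pi(F)$ are unchanged, and
$\KL(\pi\|\mu)$ grows by the entropy of $V$, which is at most $L$. Fix a $V$
for which $G^+$ grows by at most $\lambda L$. Let $b$ be the color that $M$
does \emph{not} take on $V$.

\item \emph{Reweight the other players.} Apply Lemma~\ref{lem:indep} with
cost $G^+$ and $J=\{2,\dots,k\}$ to the sets $P_i$. Here $\omega$ is uniform
on the live leaves of color $b$.

\item \emph{Discard.} Discard every live leaf of color $b$ that has
$\pi(P_i)<\theta$, and return to the cost $G$. Each leaf discarded here has
$\pi(A_i\times W_i)<\theta$, because either $\pi_1(A_i)<\theta$ or
$W_i\subseteq P_i$.
\end{enumerate}

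The five steps increase the cost by at most $\Lambda$, $1$, $\lambda L$,
$\Lambda$ and $1$, for a total of at most $3\Lambda$. Hence, throughout the
first $2s+1$ phases, the cost is at most $9s\Lambda$.

\begin{lemma}\label{lem:half}
In each of the first $2s+1$ phases, at least half of the live leaves of
color $b$ are discarded.
\end{lemma}

\begin{proof}
Let $\pi$ be the distribution after step 4, and let $\mathcal H$ be the set
of live leaves of color $b$ with $\pi(P_i)\ge\theta$. These leaves also have
$\pi_1(A_i)\ge\theta$. Suppose that $\mathcal H$ contains more than half of
the live leaves of color $b$. Then the uniform distribution on $\mathcal H$
is pointwise at most four times the distribution $\omega$ of step 1, and at
most twice that of step 4. So for a uniform $i\in\mathcal H$ and a random box
$R$ of $P_i$, Lemma~\ref{lem:indep} gives:

\begin{itemize}
\item[(a)] each fixed $E\subseteq X_1$ with $\pi_1(E)\ge\gamma$ is nearly
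independent of $A_i$, except with probability $\delta$;
\item[(b)] for $j\ge2$, each fixed $E\subseteq X_j$ with $\pi_j(E)\ge\gamma$
is nearly independent of $R_j$, except with probability $\delta$.
\end{itemize}

Call $w\in W$ a \emph{witness} for a collection of leaves in $\mathcal H$ if
\[
\Pr_{x\sim\pi_1}[f(x,w)\ne b]\ge0.4,
\quad\text{and}\quad
\Pr_{x\sim\pi_1}[f(x,w)=b\mid x\in A_i]\ge0.9
\ \text{ for every $i$ in the collection.}
\]
Draw $i_1,\dots,i_n$ independently and uniformly from $\mathcal H$. We first
use (b) to show that they usually have a witness. We then use (a) to
contradict Lemma~\ref{lem:disj}.

\smallskip\noindent
\emph{A witness exists with probability at least $0.99$.}
Independently for each $t$, let $R^t$ be a random box of $P_{i_t}$. Reveal
the pairs $(i_t,R^t)$ in order. Say that time $t$ \emph{fails} if
$\pi(R^t)<\delta\theta2^{-L}$, or if for some $j\ge2$ the side $R^t_j$ is not
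nearly independent of $E_j=\bigcap_{u<t}R^u_j$. (An empty intersection is
all of $X_j$.)

The first kind of failure has probability at most $\delta$, since $P_{i_t}$
has at most $2^L$ parts and probability at least $\theta$. If no earlier time
has failed, then
$\pi_j(E_j)\ge(1-\delta)^n(\delta\theta2^{-L})^n\ge\gamma$, so (b) applies.
Thus the probability that any time fails is at most $nk\delta=0.001$. When
none does, multiplying over times and players gives
\begin{equation}\label{eq:prod}
\pi(R^1\cap\dots\cap R^n)\ge(1-\delta)^{nk}\prod_t\pi(R^t)
\ge\frac12\prod_t\pi(R^t).
\end{equation}
By Markov's inequality, with probability at least $0.99$ the leaves
$i_1,\dots,i_n$ are such that~\eqref{eq:prod} holds with conditional
probability at least $1/2$. For such leaves, we sum over all choices of the
boxes, whose intersections are disjoint, and get
\[
\pi(P_{i_1}\cap\dots\cap P_{i_n})\ge\frac14\prod_t\pi(P_{i_t})
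\ge\frac{\theta^n}4 .
\]
On the other hand, $\pi(F)\le\eta\,G^+(\pi)\le9s\Lambda\eta<\theta^n/4$
by~\eqref{eq:par}. So some $w$ in the support lies in every $P_{i_t}$ and is
not misleading. It lies in $V$, so $M(w)\ne b$. Therefore $w$ is a witness
for $i_1,\dots,i_n$, and for every subcollection of them.

\smallskip\noindent
\emph{A protocol for disjointness.}
Alice holds $S\subseteq[n]$, Bob holds $S'\subseteq[n]$, and the leaves
$i_1,\dots,i_n$ are their public coins. Alice draws $x$ from $\pi_1$
conditioned on $\bigcap_{t\in S}A_{i_t}$. Bob takes the first witness $w$ for
$\{i_t:t\in S'\}$ in some fixed order. A party that cannot do this takes an
arbitrary input. They compute $f(x,w)$ with at most $s$ bits, and accept if
it equals $b$.

Suppose that $|S\cap S'|\le1$. Condition on the leaves $i_t$ with $t\in S'$,
and assume that they have a witness. This fixes $w$. Define two sets
$E_1\subseteq E_0\subseteq X_1$ as follows.
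\begin{itemize}
\item If $S\cap S'=\emptyset$, let $E_0=X_1$ and
$E_1=\{x:f(x,w)\ne b\}$. Then $\pi_1(E_1)/\pi_1(E_0)\ge0.4$.
\item If $S\cap S'=\{u\}$, let $E_0=A_{i_u}$ and
$E_1=\{x\in E_0:f(x,w)=b\}$. Then $\pi_1(E_1)/\pi_1(E_0)\ge0.9$.
\end{itemize}
Alice's input is drawn from $E_0\cap A$, where
$A=\bigcap_{t\in S\setminus S'}A_{i_t}$. The leaves defining $A$ are still
independent and uniform. Intersect $E_0$ and $E_1$ with these sets one at a
time, applying (a) to both current sets. As long as near independence has
held, both have probability at least $0.4(1-\delta)^n\theta^n\ge\gamma$. So,
except with probability $2n\delta\le0.001$,
\[
\frac{\pi_1(E_1\cap A)}{\pi_1(E_0\cap A)}
\ge\Big(\frac{1-\delta}{1+\delta}\Big)^n\,\frac{\pi_1(E_1)}{\pi_1(E_0)}
\ge0.99\,\frac{\pi_1(E_1)}{\pi_1(E_0)} .
\]
Now $0.99\cdot0.999\cdot0.99>0.97$. Hence the protocol rejects disjoint sets
with probability at least $0.97\cdot0.4>1/3$, and accepts uniquely
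intersecting sets with probability at least $0.97\cdot0.9>5/6$. Since
$n>C_0s$, this contradicts Lemma~\ref{lem:disj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Each color has at most $2^s$ leaves, so $s+1$ halvings remove all of them.
By Lemma~\ref{lem:half}, the process stops within $2s+1$ phases, with all
leaves of some color $b$ discarded and with $G(\pi)\le9s\Lambda$.
By~\eqref{eq:par},
\[
\Pr_\pi[f=b]\le\pi(U)\le9s\Lambda\,2^s\theta<(2\cdot2^s)^{-k},
\qquad
\KL(\pi\|\mu)\le9s\Lambda/\lambda=O(s^{20}).
\]
Apply Lemma~\ref{lem:round} to the indicator of $f=b$. It gives a
monochromatic box $B$ with $\pi_j(B_j)\ge1/2$ for all $j$. By the data
processing inequality,
$\KL(\pi_j\|\mu_j)\ge\frac12\ln(1/\mu_j(B_j))-\ln2$. Summing over $j$ gives
$\ln(1/\mu(B))\le2\KL(\pi\|\mu)+2k=O(s^{20})$.
\end{proof}

\paragraph{From boxes to protocols.}
We need a measure of progress that one player can reduce alone.

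\begin{definition}
A \emph{weighted expansion} of a real function $T$ on a box consists of a
finite list of functions $g_{j,a}$ of $x_j$ for each player $j$, weights
$p_j(a)>0$, and an identity
\[
T(x_1,\dots,x_k)=\sum_{a_1,\dots,a_k}t_{a_1\dots a_k}
\prod_jg_{j,a_j}(x_j)
\]
in which every nonzero coefficient satisfies $\prod_jp_j(a_j)\ge1$. Its
\emph{size} is $\prod_j\sum_ap_j(a)$. Let $\Phi(T)$ be the infimum of the
sizes of weighted expansions of $T$.
\end{definition}

Three properties are immediate. Restricting $T$ to a smaller box cannot
increase $\Phi$. If $T\ne0$, then $\Phi(T)\ge1$. And $\Phi(T)$ is at most the
product of the ranks of the flattenings, as we see by taking bases of the
spaces $V_j$ with unit weights.

\begin{lemma}\label{lem:pot}
Suppose that $T\ne0$ vanishes on a nonempty box $B$. Then there is a player
$j$ such that the restriction $T'$ of $T$ to inputs with $x_j\in B_j$
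satisfies $\Phi(T')\le(1-\frac1{2k})\Phi(T)$.
\end{lemma}

\begin{proof}
Take a weighted expansion of size less than $1.2\,\Phi(T)$, and list the
functions of each player $j$ in order of nonincreasing weight. Call a
function \emph{inner} if its restriction to $B_j$ is not spanned by the
restrictions of the earlier functions, and \emph{outer} otherwise. Every
outer function $g$ can be written as $g'$ plus a combination of earlier inner
functions, where $g'$ vanishes on $B_j$. Replace $g$ by $g'$, with the same
weight, and substitute into the expansion. Each index is replaced only by
indices of at least the same weight, so we still have a weighted expansion,
of the same size.

On $B$, only the terms whose $k$ factors are all inner survive, and these
products are linearly independent on $B$. As $T$ vanishes on $B$, their
coefficients are zero. So every nonzero term has an outer factor. We
therefore get another weighted expansion if we double the weights of all
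outer functions and then halve all the weights of player 1.

Let $\alpha_j$ be the fraction of player $j$'s original weight that is inner.
The change multiplies the size by $\frac12\prod_j(2-\alpha_j)$. If every
$\alpha_j\ge1-\frac1{2k}$, this factor is at most $\sqrt e/2<1/1.2$, which
contradicts the definition of $\Phi$. So $\alpha_j<1-\frac1{2k}$ for some
$j$. On inputs with $x_j\in B_j$, the outer functions of player $j$ vanish.
Deleting them multiplies the original size by $\alpha_j$. Now let the size
tend to $\Phi(T)$; some $j$ occurs infinitely often.
\end{proof}

With this lemma we can carry out the recursion of Nisan and
Wigderson~\cite{NW} for $k$ players.

\begin{lemma}\label{lem:protocol}
Suppose that all flattenings of $f$ and $1-f$ have rank at most $2^s$. Suppose
also that every nonempty box $Q$ contains a monochromatic box with at least
$e^{-\sigma}|Q|$ elements. Then $D(f)=O(k^3s(\sigma+s))$.
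\end{lemma}

\begin{proof}
A $\{0,1\}$-matrix of rank $r$ has at most $2^r$ distinct rows. Keeping one
input for each distinct row, we may assume that $|X_j|\le2^{2^s}$ for all
$j$.

The protocol runs in rounds, and maintains a publicly known box $Q$ that
contains the input. At the start of a round, the players construct boxes
$Q^1=Q,Q^2,\dots$ without communicating. If $f$ is constant on $Q^t$, the
sequence ends. Otherwise they take a monochromatic box $B^t\subseteq Q^t$
with $|B^t|\ge e^{-\sigma}|Q^t|$, of color $b$ say. They apply
Lemma~\ref{lem:pot} to $f-b$ on $Q^t$ and obtain a player $j_t$. The box
$Q^{t+1}$ is $Q^t$ with $B^t_{j_t}$ removed from side $j_t$. It is nonempty,
since restricting that side to $B^t_{j_t}$ strictly reduces $\Phi$. Also
$|Q^{t+1}|\le(1-e^{-\sigma})|Q^t|$, so the sequence has length
$O(e^\sigma k2^s)$.

Each player $j$ now writes the least $t$ with $j_t=j$ and $x_j\in B^t_j$, or
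reports that there is none. This takes $O(k(\sigma+s))$ bits in all. If no
index is written, the input lies in the last box of the sequence, and the
value of $f$ is known. Otherwise let $t$ be the least index written. The
input lies in $Q^t$ and has $x_{j_t}\in B^t_{j_t}$, and these two conditions
define the next box $Q$.

Consider the product $\Phi(f)\Phi(1-f)$ for the restriction of $f$ to $Q$.
It is at most $2^{2ks}$ initially, and at least $1$ while $f$ is not constant
on $Q$. Each round multiplies it by at most $1-\frac1{2k}$. So there are
$O(k^2s)$ rounds.
\end{proof}

\paragraph{Finishing the proof.}
Let $f$ be $s$-simple. Theorem~\ref{thm:box} applies to the restriction of
$f$ to every nonempty box, so Lemma~\ref{lem:protocol} gives
$D(f)=O(s^{24})$. Choose an integer $s_0\ge3$ so large that all the estimates
above hold, and $D(f)\le s^{25}$, whenever $s\ge s_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
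For $k=2$ we have $D(f)=D_1(f)\le c$. Let $k\ge3$ and
$s=(s_0c)^{25^{k-3}}$, so that $s\ge\max(s_0,kc)$. We check that $f$ is
$s$-simple. First, $D_1(f)\le c\le s$. Second, every slice satisfies
$D_j(f_x)\le c$ for the players $j=2,\dots,k-1$, so $D(f_x)\le s$ by
induction. Third, the first $k-1$ flattenings of $f$ and of $1-f$ have rank
at most $2^c$, so the last has rank at most $2^{(k-1)c}\le2^s$. Hence
$D(f)\le s^{25}=(s_0c)^{25^{k-2}}$.
\end{proof}

\subsection{Extensions to larger outputs and to rank bounds}

Theorem~\ref{thm:main} extends to total functions with any set of outputs.
If $D_1(f)\le c$, then $f$ takes at most $2^c$ values. We encode them with
$c$ bits and apply the theorem to each bit, losing a factor of $c$.

The theorem also shows that the conjecture used in~\cite{DKW} is no stronger
than the original conjecture of Lov\'asz and Saks~\cite{LS}. The \emph{rank}
of $f$ is the least number of real functions of the form $\prod_jg_j(x_j)$
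whose sum is $f$.

\begin{corollary}
For every fixed $k\ge3$, the following statements are equivalent.
\begin{enumerate}
\item There is a polynomial $q$ such that $D(f)\le q(\log\mathrm{rank}f)$
for all nonzero two-player Boolean functions $f$.
\item There is such a polynomial for $k$-player Boolean functions.
\end{enumerate}
\end{corollary}

\begin{proof}
Every flattening of $f$ has rank at most $\mathrm{rank}f$. So the first
statement bounds each $D_j(f)$, and Theorem~\ref{thm:main} gives the second.
For the converse, add players who have only one possible input.
\end{proof}

\section{Negative Results}

Theorem~\ref{thm:main} assumes

\medskip
{\bf (i)} that the function is total,

\smallskip
{\bf (ii)} that $k-1$ of the players can each be separated cheaply from the
rest, and

\smallskip
{\bf (iii)} that the protocols are deterministic.

\medskip\noindent
None of these assumptions can be dropped. For (iii) this is the theorem
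of~\cite{DKW}. For (i) and (ii), standard variants of the equality problem
suffice.

\subsection{Promise Functions}

A protocol for a partial function has to be correct only on the inputs where
the function is defined.

\begin{theorem}
For every $N\ge2$ there is a partial Boolean function $f$ of three $N$-bit
strings with $D_S(f)\le1$ for all $S$ and $D(f)\ge N-1$.
\end{theorem}

\begin{proof}
Let $f=1$ if the three strings are equal, and $f=0$ if they are pairwise
distinct. In any partition, some party holds two of the strings and can
announce the answer. A box that contains $(x,x,x)$, $(y,y,y)$ and $(z,z,z)$
for distinct $x,y,z$ also contains $(x,y,z)$. So a leaf of a three-player
protocol contains at most two inputs of value $1$, and there are at least
$2^{N-1}$ leaves.
\end{proof}

In our proof, totality is what makes guessing possible: $f(x,w)$ is defined
for every guess $x$, and agrees with every protocol for $f$.

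\subsection{Fewer Partitions}

\begin{theorem}
For all $k\ge3$ and $N\ge1$ there is a total function $f$ with $D_j(f)\le1$
for $j=1,\dots,k-2$ and $D(f)\ge N$.
\end{theorem}

\begin{proof}
Let $f$ indicate whether the last two players hold the same $N$-bit string.
A party holding both strings can announce the answer. In a $k$-player
protocol, with the other inputs fixed, the $2^N$ equal pairs must reach
distinct leaves.
\end{proof}

\section{Concluding Remarks}

We have shown that, for total functions and a fixed number of players,
partition arguments determine deterministic communication complexity up to a
polynomial. As in the one-way setting of~\cite{FMSSS}, the players make up
for an input they cannot see by guessing one that is consistent with a
transcript. With interaction the guesses are imperfect, but the hardness of
disjointness shows that they still rule out half of the leaves of one color
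at a time.

Two quantitative questions remain. The first is whether $D(f)$ is bounded by
a single polynomial in $k$ and $\max_SD_S(f)$. Our inductive step is
polynomial in $k$, and the loss comes from applying it $k-2$ times. The
second is to find the right exponent for three players. We know of no
example in which the gap is superlinear.

\end{document}
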